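\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ent}{\mathsf{H}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sys}{sys}
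\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Lagrange spectrum of a typical translation surface]{The Lagrange spectrum of a typical translation surface has no Cantor part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Lagrange spectrum of almost every translation surface of genus at least two, and more generally of almost every surface in an invariant locus of rank at least two. We prove that each accumulation point of this spectrum is a limit of intervals contained in it. Thus the spectrum passes directly from being finite to containing intervals, and it does so exactly where the corresponding directions acquire positive Hausdorff dimension. The proof views Teichm\"uller disks as projective lines which slice the Cantor sets of Rauzy--Veech induction.
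\end{abstract}

\maketitle

\section{Introduction}

For an irrational number $\alpha$ put $L(\alpha)=\limsup_{p,q\to\infty}1/(q|q\alpha-p|)$. The finite values of $L$ form the Lagrange spectrum $\cL$, which also records the asymptotic depths of cusp excursions on the modular surface. Markoff showed that $\cL$ starts with a sequence converging to $3$, and Hall~\cite{Hall} that it ends with a half-line; see~\cite{CF}. After $3$ comes a \emph{Cantor part}, by which we mean an open interval where the spectrum is uncountable and nowhere dense. Indeed, Moreira~\cite{Mo} proved that
\begin{equation}\label{eq:Moreira}
\dim\bigl(\cL\cap(0,t)\bigr)=\min\bigl\{1,\,2\dim\{\alpha: L(\alpha)<t\}\bigr\},
\end{equation}
where $\dim$ is Hausdorff dimension, and that this is a continuous function of $t$. It is positive for $t>3$ and reaches $1$ only at $3.334384\ldots$, see~\cite{MMPV}.

Hubert, Marchese and Ulcigrai~\cite{HMU} carried these notions over to translation surfaces. If a translation surface $X$ has no vertical saddle connection, set
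\[
L(X):=\limsup_{|\Im v|\to\infty}\frac{\Area(X)}{|\Re v|\cdot|\Im v|},
\]
where $v$ runs over the displacement vectors of saddle connections. Given a surface $S$, let $L_S(\theta):=L(r_\theta S)$, where the rotation $r_\theta$ makes the direction $\theta$ vertical. We always discard the countably many directions of saddle connections. The \emph{Lagrange spectrum} $\cL(S)$ is the set of finite values of $L_S$. For a torus it is $\cL$. Artigiani, Marchese and Ulcigrai~\cite{AMU} proved that $\cL(S)$ contains a half-line whenever $S$ is a Veech surface.

In this paper we look at the whole spectrum of a \emph{typical} surface. By an \emph{invariant locus} $\cM$ we mean the closure of a $\GL^+(2,\RR)$-orbit in a stratum. By~\cite{EM,EMM}, it is linear in period coordinates and carries a natural ergodic measure, to which the words ``almost every'' will refer. The \emph{rank} of $\cM$ is half the rank of the intersection form on its tangent space~\cite{AEM,Wright}. A connected component of a stratum in genus $g$ has rank $g$, and the orbit of a Veech surface has rank one. Our main result is the following.

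\begin{thm}[No Cantor part]\label{thm:main}
Let $\cM$ be an invariant locus of rank at least two. There are a non-empty open set $U\subset\RR$ and a countable set $E\subset\RR$, with no accumulation point outside $\overline U$, such that for almost every $S\in\cM$
\[
U\subset\cL(S)\subset\overline U\cup E .
\]
In particular the set of accumulation points of $\cL(S)$ is the closure of its interior.
\end{thm}

So for a typical surface there is no infinite Markoff sequence followed by a fractal regime: intervals begin at the first accumulation point. The next result identifies that point.

\begin{thm}[The transition]\label{thm:transition}
In the setting of Theorem~\ref{thm:main} let $t_*:=\inf U$. The following hold for almost every $S\in\cM$.
\begin{enumerate}
\item If $t<t_*$, then $\cL(S)\cap(0,t)$ is finite and $\dim\{\theta:L_S(\theta)<t\}=0$.
\item If $t>t_*$, then $\cL(S)\cap(0,t)$ contains an interval and $\dim\{\theta:L_S(\theta)<t\}>0$.
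\end{enumerate}
Moreover $t_*\le C\,c(\cM)$, where $C$ is an absolute constant and $c(\cM)$ is the Siegel--Veech constant of $\cM$ for saddle connections.
\end{thm}

In place of~\eqref{eq:Moreira} we thus find a function which jumps from $0$ to $1$. The torus shows that the hypothesis on the rank cannot be dropped. For the principal stratum in genus $g$, the last assertion and~\cite[Theorem~E]{MRR} give $t_*=O(g^2)$. We do not know whether isolated values really occur. The proof shows that one can only come from a horseshoe of the Teichm\"uller flow whose entropy is exactly $\dim_{\mathbb C}\cM-2$. We also make no claim about the gaps of $\overline U$.

Let us compare these statements with earlier work. The union of the spectra of all surfaces in an invariant locus is closed, and pseudo-Anosov values are dense in it~\cite{HMU}. Boshernitzan and Delecroix~\cite{BD} found the smallest value in each stratum, and pointed out that no general analogue of the theorems of Markoff and Moreira was known. The bottom of the spectrum of one square-tiled orbit is analysed in~\cite{HLMU}. The proof of~\cite{AMU}, and its extension to hyperbolic surfaces~\cite{AMU2}, use a lattice and concern large values. For an arbitrary surface, the directions with finite value have full dimension~\cite{KW}.

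Finding intervals as early as dimension allows is usually a problem about sums of thin Cantor sets. For generic surface horseshoes it was solved by Moreira and Roma\~na~\cite{MR} and by Lima and Moreira~\cite{LM}, using the theorem of Moreira and Yoccoz~\cite{MY}. That method perturbs the dynamics, which is not possible here. For $\cL$ itself, explicit intervals below Hall's ray appear in the recent preprint~\cite{Int}. Simultaneous approximation, treated by different methods in~\cite{CWZ,Kl}, is another setting where higher dimension changes the shape of the spectrum.

Our proof runs as follows. In Rauzy--Veech coordinates a Teichm\"uller geodesic is a pair $(a,b)$ of points of a projective space, its future and its past. Its Teichm\"uller disk is the line through $a$ and $b$. The futures of a bounded family of geodesics form a Cantor set, and a typical line can only meet this set if its codimension is at most one. We show that near an accumulation point of the spectrum the codimension is strictly less than one, for both futures and pasts. Here we combine an entropy argument of Ledrappier--Young type~\cite{LY} with Ren's radial projection theorem~\cite{Ren}, which extends work of Orponen, Shmerkin and Wang~\cite{OSW}. Pairing such entropy formulas with projection theorems is an idea from self-affine geometry, see~\cite{Barany,Rapaport}.

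As in Hall's scheme, we then insert a high word between low ones. The resulting value is a symplectic product of $a$ and $b$. In rank at least two this product is curved enough to produce intervals by Fourier analysis, as in the Mattila--Sj\"olin theorem on distance sets~\cite{MS} and its extensions~\cite{GIT}. Finally, a Baire category argument realizes all the values of an interval on one and the same line.

\subsection*{Structure of the paper}
In \S~\ref{sec:background} we recall Rauzy--Veech induction and pass from surfaces to lines. In \S~\ref{sec:horseshoes} we restrict the horseshoes which a typical surface can see. In \S~\ref{sec:intervals} we construct the intervals, assuming two results which are proved in \S~\ref{sec:lines} and \S~\ref{sec:form}. Theorem~\ref{thm:transition}, and with it the fact that $U\neq\varnothing$, is proved in \S~\ref{sec:transition}. Appendix~\ref{sec:appendix} contains two elementary lemmas on hyperplanes.

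\section{Background}\label{sec:background}

\subsection{Basic notation}
We write $x\lesssim y$ if $x\le Cy$ for a constant $C$, and $x\asymp y$ if $x\lesssim y\lesssim x$. Norms are Euclidean, and $\BB(a,r)$ is a ball. A non-zero compactly supported measure is \emph{$s$-Frostman} if balls of radius $r$ have mass $\lesssim r^s$. If the total variation of a complex measure $\mu$ on $\RR^q$ is $s$-Frostman, then (see~\cite[\S3.8]{Mattila})
\begin{equation}\label{eq:Frostman}
\int_{|z|\le R}|\widehat\mu(z)|^2\,dz\lesssim R^{q-s},\qquad R\ge1 .
\end{equation}

\subsection{Rauzy--Veech induction}
For the following facts see~\cite{Yoccoz,AGY}. Fix a stratum of complex dimension $D$ and let $\Delta=(0,\infty)^D$. Each vertex $\pi$ of its Rauzy diagrams comes with an open convex cone $\Theta_\pi\subset\RR^D$, whose closure contains no line. The zippered rectangle construction gives a surface $X_\pi(\lambda,\tau)$ with period coordinates $\lambda+i\tau$ for each $(\lambda,\tau)\in\Delta\times\Theta_\pi$. Every surface without vertical saddle connections is of this form. Its area is $A(\lambda,\tau)>0$, where $A=A_\pi$ is the intersection form, an alternating bilinear form.

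A path $w$ from $\pi$ to $\pi'$ has a matrix $B_w\in\SL(D,\ZZ)$, whose entries are at least those of the identity. We have $B_{ww'}=B_wB_{w'}$ and
\[
B_w\Delta\subset\Delta,\qquad B_w^{-1}\Theta_\pi\subset\Theta_{\pi'},\qquad X_\pi(B_w\lambda,\tau)=X_{\pi'}(\lambda,B_w^{-1}\tau).
\]
In particular $B_w$ respects the forms $A$. The two arrows leaving a vertex give disjoint cones $B_w\Delta$, and the two arrows entering it give disjoint cones $B_w^{-1}\Theta_\pi$. The surface $X_\pi(\lambda,\tau)$ has no vertical saddle connection exactly when $\lambda$ lies in $B_w\Delta$ for all initial segments $w$ of an infinite path. We then write $(\pi_n,\lambda_n,\tau_n)$ for the data after $n$ steps.

A path is \emph{strongly positive} if $B_w$ and $B_w^{-1}$ send the closures of the cones, minus the origin, into the open cones. This holds for any concatenation of $3D$ paths with positive matrices~\cite[\S4]{AGY}. Such a path contracts both Hilbert metrics.

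We use three results of~\cite[\S1 and \S4]{HMU}.
\begin{enumerate}
\item[(R1)] $L(X)$ is unchanged by matrices which preserve the vertical direction. The number $L(X_\pi(\lambda,\tau))$ depends only on $\pi$ and the ray of $\lambda$, and we denote it by $L(\lambda)$. If $X$ has area one, then $L(X)=\limsup_{t\to\infty}2/\sys(g_tX)^2$, where $g_t$ is the Teichm\"uller flow and $\sys$ is the length of the shortest saddle connection.
\item[(R2)] For each $\pi$ there is a finite set $\Xi_\pi$ of linear forms such that
\[
L(\lambda)=\limsup_{n\to\infty}f(\pi_n,\lambda_n,\tau_n),\qquad\text{where}\quad f(\pi,\lambda,\tau):=\max_{\xi\in\Xi_\pi}\frac{A(\lambda,\tau)}{|\xi(\lambda)\,\xi(\tau)|}.
\]
\item[(R3)] For each $M$ there is $N$ such that, if $L(\lambda)\le M$, then all sufficiently late subpaths of length $N$ of the path of $\lambda$ have positive matrices. After enlarging $N$, they are strongly positive.
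\end{enumerate}

\subsection{Invariant loci and lines}
From now on $\cM$ is an invariant locus of rank at least two and complex dimension $h\geq4$. By~\cite{EM,EMM}, the closed set $X_\pi^{-1}(\cM)$ is locally a finite union of spaces $V\times V$, where $V\subset\RR^D$ has dimension $h$. Since the cones are convex, it is a locally finite union of sets
\[
C^+\times C^-,\qquad C^+:=V\cap\Delta,\quad C^-:=V\cap\Theta_\pi .
\]
We call such a pair $(\pi,V)$ a \emph{state}. There are countably many states, and $A|_V$ has rank at least $4$. An arrow from $(\pi,V)$ to $(\pi',V')$ is a Rauzy arrow $w$ with $B_wV'=V$. From now on paths are paths of states. We normalize Lebesgue measure on each $V$ so that its square is the natural measure of $\cM$. Then all the maps $B_w\colon V'\to V$ preserve volume.

We identify points of $\PP C^\pm$ with unit vectors. A \emph{line} is a projective line in some $\PP V$ which meets both $\PP C^+$ and $\PP C^-$. Lines form an open subset of a Grassmannian, on which we use Lebesgue measure. A line \emph{belongs to} $S$ if it is spanned by $\lambda\in C^+$ and $\tau\in C^-$ with $X_\pi(\lambda,\tau)\in\GL^+(2,\RR)\cdot S$.

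\begin{lem}\label{lem:lines}
\begin{enumerate}
\item If $\ell$ belongs to $S$, then $\ell\cap\PP C^+$ parametrizes projectively an arc of directions of $S$, and the direction with parameter $a$ has value $L(a)$. For given $S$ there are countably many such parametrizations, and they cover all directions without saddle connections.
\item Let $\cE$ be a Borel set of lines. If $\cE$ is null, then for almost every $S$ no line of $\cE$ belongs to $S$. Otherwise, for almost every $S$ some line of $\cE$ belongs to $S$.
\end{enumerate}
\end{lem}

\begin{proof}
A vector $a\in C^+$ in the span of $\lambda$ and $\tau$ has $A(a,\tau)>0$, so it is a positive multiple of some $\lambda+s\tau$. The surface $X_\pi(\lambda+s\tau,\tau)$ is the shear of $X_\pi(\lambda,\tau)$ which makes the direction $(-s,1)$ vertical. The parametrization is determined by the state and by an integral basis of the relative homology of $S$. With (R1), this gives (1).

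Let $Y$ be the set of surfaces $X_\pi(\lambda,\tau)$ with $\lambda,\tau$ spanning a line of $\cE$. It is null exactly when $\cE$ is. It meets each orbit in an open subset of that orbit, so its saturation is a union of countably many translates of $Y$. Now (2) follows from ergodicity.
\end{proof}

\section{Lagrange values via horseshoes}\label{sec:horseshoes}

\subsection{Horseshoes}
Let $\Sigma_N$ be the set of bi-infinite paths all of whose subpaths of length $N$ are strongly positive, and let $\sigma$ be the shift. If a state is preceded and followed by strongly positive paths of length $N$, then its set $C^+\times C^-$ meets a fixed compact subset of $\Delta\times\Theta_\pi$. There are only finitely many such states, so $\Sigma_N$ is a subshift of finite type.

For $x\in\Sigma_N$, the cones $B_{x_0\cdots x_n}C^+$ shrink to a point $a(x)\in\PP C^+$, and the cones $B_{x_{-n}\cdots x_{-1}}^{-1}C^-$ shrink to a point $b(x)\in\PP C^-$. They do so exponentially fast, so $a$ and $b$ are H\"older continuous. We write $f(x)$ for the value of $f$ at $(a(x),b(x))$. The function $1/f$ is continuous on $\Sigma_N$, and $L(a(x))=\limsup_n f(\sigma^nx)$.

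\begin{defi}
A \emph{horseshoe} is an irreducible subshift of finite type $\Lambda$ of some $\Sigma_N$ on which $f$ is finite. Its \emph{height} and \emph{entropy} are
\[
\hgt(\Lambda):=\max_\Lambda f,\qquad \eta(\Lambda):=\inf\Bigl\{u:\sum_w\|B_w\|^{-u}<\infty\Bigr\},
\]
where $w$ runs over the finite paths of $\Lambda$. It is \emph{spanning} if, at some state $(\pi,V)$, the points $a(x)$ with $x\in\Lambda$ do not lie in finitely many hyperplanes of $V$.
\end{defi}

There are countably many horseshoes. If $\Lambda$ is spanning, then the points $a(x)$, with $x$ in any given non-empty cylinder, span the corresponding space $V$. Indeed, by irreducibility, finitely many linear images of this set cover all the points $a(x)$.

For a unit vector $b\in C^-$ let $Y_b:=\{y\in V/\RR b: A(y,b)=1\}$. This is a Euclidean affine space of dimension $h-2$. It is a chart for the lines through $b$: the line through $b$ and $a\in C^+$ has coordinate $a/A(a,b)$.

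\begin{lem}\label{lem:estimates}
Let $w$ be a finite path of a horseshoe $\Lambda$. Let $a\in C^+$ at its final state and $b\in C^-$ at its initial state be unit vectors in fixed compact sets. With constants independent of $w$, the following hold.
\begin{enumerate}
\item $|B_wa|\asymp\|B_w\|\asymp\|B_w^{-1}\|\asymp|B_w^{-1}b|$.
\item Let $x,x'\in\Lambda$ be at the same state at time $0$, and let the future of $x$ begin with $w$. If that of $x'$ also does, then $|A(a(x),a(x'))|\lesssim\|B_w\|^{-2}$. If not, then $\dist(a(x),a(x'))\gtrsim\|B_w\|^{-2}$.
\item Let $b'=B_w^{-1}b/|B_w^{-1}b|$. The action of $B_w$ on lines is an affine map $Y_{b'}\to Y_b$, with Lipschitz constant $\lesssim1$ and Jacobian $\asymp\|B_w\|^{2-h}$.
\end{enumerate}
The same holds with past and future exchanged.
\end{lem}

\begin{proof}
(1) For a small $c>0$ and all unit vectors $v$, both $a\pm cv$ lie in $\Delta$. So do their images, and since $\overline\Delta$ contains no line we get $|B_wv|\lesssim|B_wa|$. In the same way $\|B_w^{-1}\|\lesssim|B_w^{-1}b|$. By strong positivity the directions of $B_wa$ and $B_w^{-1}b$ stay in compact subsets of the open cones. Hence $|B_wa|\asymp A(B_wa,b)=A(a,B_w^{-1}b)\asymp|B_w^{-1}b|$.

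(2) The first claim follows from (1) and the invariance of $A$. For the second, let $w'$ be the longest common beginning of the two futures. By compactness, futures with different first arrows give points at distance $\gtrsim1$. The projective action of $B_{w'}^{-1}$ has Lipschitz constant $\lesssim\|B_{w'}\|\,\|B_{w'}^{-1}\|\lesssim\|B_w\|^2$.

(3) Put $\rho=|B_w^{-1}b|\asymp\|B_w\|$. The map is induced by $\rho^{-1}B_w$, which has bounded norm. Since $B_w$ preserves volume and $B_wb'=\rho^{-1}b$, it has Jacobian $\asymp\rho$ on the quotient spaces, which have dimension $h-1$. So $\rho^{-1}B_w$ has Jacobian $\asymp\rho^{2-h}$ on them. It matches the forms $A(\cdot,b')$ and $A(\cdot,b)$, whose norms are $\asymp1$, so the same estimate holds on their level sets.
\end{proof}

By (1), up to a bounded error $\log\|B_w\|$ is a Birkhoff sum of the positive H\"older function $r(x)=\log|B_{x_0}a(\sigma x)|$. So $\eta(\Lambda)$ is the zero of the pressure of $-ur$. Equilibrium states of H\"older functions are unique and fully supported~\cite{Bowen}. Therefore
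\begin{equation}\label{eq:strict}
\Lambda'\subsetneq\Lambda\quad\Longrightarrow\quad\eta(\Lambda')<\eta(\Lambda).
\end{equation}

\subsection{The horseshoes seen by a typical surface}
A direction \emph{ends in} $\Lambda$ if, for some parameter $a$ of it, a tail of the path of $a$ is the future of a point of $\Lambda$.

\begin{lem}\label{lem:approx}
If $L_S(\theta)=t<\infty$, then $\theta$ ends in horseshoes whose heights are arbitrarily close to $t$.
\end{lem}

\begin{proof}
Take $N$ from (R3). The path of $\theta$ eventually visits only finitely many states. For $n\geq N$, the words of length $2n+1$ which occur in it infinitely often define an irreducible subshift of finite type $\Lambda_n\subset\Sigma_N$, and a tail of the path is a future of $\Lambda_n$. By (R2) and the uniform continuity of $1/f$, we have $\max_{\Lambda_n}f\to t$.
\end{proof}

\begin{prop}\label{prop:upper}
For almost every $S$ the following holds for all horseshoes $\Lambda$. If some direction of $S$ ends in $\Lambda$, then $\Lambda$ is spanning and $\eta(\Lambda)\ge h-2$. The set of such directions has dimension at most $(\eta(\Lambda)-h+2)/2$.
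\end{prop}

\begin{proof}
Fix $\Lambda$ and a state. Let $K$ be the set of points $a(x)$, $x\in\Lambda$, at this state, and let $K_w\subset K$ correspond to the futures which begin with $w$. By Lemma~\ref{lem:lines} it suffices to study $\ell\cap K$ for almost every line $\ell$.

If $\Lambda$ is not spanning, then $K$ lies in finitely many hyperplanes, and it has measure zero in each of them by Lemma~\ref{lem:null}. So almost every line misses $K$.

Next let $u\ge0$ satisfy $h-2+2u>\eta(\Lambda)$. Fix $b\in\PP C^-$. By Lemma~\ref{lem:estimates}(3), the lines through $b$ which meet $K_w$ have measure $\lesssim\|B_w\|^{2-h}$ in $Y_b$. Hence
\[
\sum_{w:\ \ell\cap K_w\ne\varnothing}\|B_w\|^{-2u}
\]
has finite integral over $Y_b$. By Fubini it is finite for almost every $\ell$. If $\eta(\Lambda)<h-2$ we may take $u=0$, and then $\ell$ misses $K$. In general, $A$ is a non-zero area form on the plane $\ell$, so $\ell\cap K_w$ has diameter $\lesssim\|B_w\|^{-2}$ by Lemma~\ref{lem:estimates}(2). Thus $\dim(\ell\cap K)\le u$.
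\end{proof}

Let $\cT$ be the countable set of heights of spanning horseshoes with $\eta\ge h-2$. The last two results give
\begin{equation}\label{eq:inT}
\cL(S)\subset\overline{\cT}\qquad\text{for almost every }S.
\end{equation}

\begin{lem}\label{lem:glue}
If $t$ is an accumulation point of $\cT$, there are spanning horseshoes with $\eta>h-2$ whose heights are arbitrarily close to $t$.
\end{lem}

\begin{proof}
Take spanning horseshoes $\Lambda_i$ with $\eta(\Lambda_i)\ge h-2$ and distinct heights tending to $t$. Applying (R3) to a point with dense forward orbit in each of them, we see that they lie in one $\Sigma_N$. So for each $n$ there are $i\ne j$, both larger than $n$, such that $\Lambda_i$ and $\Lambda_j$ share a word of length $2n+1$. The words of this length which occur in $\Lambda_i$ or $\Lambda_j$ define an irreducible subshift of finite type $\Lambda$ containing both. As $n\to\infty$ we have $\max_\Lambda f\to t$, by uniform continuity. The horseshoe $\Lambda$ is spanning, and it contains one of $\Lambda_i,\Lambda_j$ strictly. We conclude by~\eqref{eq:strict}.
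\end{proof}

\section{Existence of intervals}\label{sec:intervals}

In this section we show that there are intervals in the spectrum near the height of every horseshoe provided by Lemma~\ref{lem:glue}. We first state the two results on which the construction rests.

\subsection{Lines through limit sets}
It is convenient to pass to full shifts, and to allow infinite alphabets.

\begin{defi}
A \emph{system} is a finite or countable set $W$ of loops at one state $(\pi,V)$, such that no element is a proper beginning or ending of another, and all bi-infinite concatenations lie in one horseshoe.
\end{defi}

A sequence $\omega\in W^\ZZ$ has a future $a(\omega)$, given by $\omega_0\omega_1\cdots$, and a past $b(\omega)$. We let $K^+(W)$ and $K^-(W)$ be the sets of these points, and $\ell(\omega)$ be the line through $a(\omega)$ and $b(\omega)$. With $\sigma$ now denoting the shift of $W^\ZZ$, we have
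\begin{equation}\label{eq:equivariance}
\ell(\sigma^n\omega)=B_{\omega_0\cdots\omega_{n-1}}^{-1}\,\ell(\omega).
\end{equation}
Let $F(\omega)$ be the maximum of $f$ over the steps of the loop $\omega_0$, so that $L(a(\omega))=\limsup_nF(\sigma^n\omega)$. The \emph{height} of $W$ is $\sup F$. We call $W$ \emph{spanning} if $K^+(W)$ spans $V$, and \emph{supercritical} if $\sum_{w\in W}\|B_w\|^{2-h}>1$.

Spanning is a stable property. If a set of futures spans $V$, then there are $h$ cylinders meeting it such that any choice of one point from the closure of each is a basis.

\begin{lem}\label{lem:system}
Let $\Lambda$ be a spanning horseshoe, let $0<u<\eta(\Lambda)$ and let $\delta>0$. There is a finite spanning system $W$ with $\sum_{w\in W}\|B_w\|^{-u}>1$ and height in $(\hgt(\Lambda)-\delta,\hgt(\Lambda)]$.
\end{lem}

\begin{proof}
Present $\Lambda$ by a strongly connected graph whose vertices are its words of some fixed length. Let $W$ consist of the closed paths of length $n$ at a given vertex, where $n$ is a large multiple of the period of the graph. Any path which is shorter by a fixed amount extends to such a closed path. So the sum grows exponentially with $n$, the height tends to $\hgt(\Lambda)$, and $W$ is spanning by stability.
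\end{proof}

For a probability vector $p$ on $W$ put
\[
\Ent(p):=-\sum_w p_w\log p_w,\qquad \chi(p):=\sum_w p_w\log\|B_w\| .
\]
We only use vectors with all $p_w>0$ and with both sums finite. If $\sum_w\|B_w\|^{-u}>1$, there is such a vector with $\Ent(p)>u\chi(p)$. To see this, take $p_w$ proportional to $\|B_w\|^{-u}$ on a finite subset where the sum exceeds $1$, and then give the remaining letters small and rapidly decreasing weights.

\begin{thm}\label{thm:lines}
Let $W$ be a spanning system and suppose that
\[
\gamma:=\frac12\Bigl(\frac{\Ent(p)}{\chi(p)}-h+2\Bigr)>0 .
\]
Let $\omega$ have law $p^\ZZ$. Then:
\begin{enumerate}
\item almost surely $\dim\bigl(\ell(\omega)\cap K^+(W)\bigr)\ge\gamma$;
\item each of $K^+(W)$ and $K^-(W)$ carries an $s$-Frostman measure with $s>h-2$;
\item the law of $\ell(\omega)$ is absolutely continuous.
\end{enumerate}
\end{thm}

\subsection{Values of the area form}
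The second result takes the place of Hall's theorem on sums of Cantor sets. It is the only step which uses the rank.

\begin{prop}\label{prop:form}
Let $A$ be an alternating form of rank at least $4$ on a space $V$ of dimension $h$, and let $\xi\neq0$ be a linear form. Suppose that the compact sets $K_1,K_2\subset\PP V\setminus\PP\ker\xi$ carry $s$-Frostman measures, where $s>h-2$. Then the set
\[
\Bigl\{\frac{A(a,b)}{\xi(a)\xi(b)}:\ a\in K_1,\ b\in K_2\Bigr\}
\]
has non-empty interior.
\end{prop}

\subsection{Concluding arguments for the existence of intervals}

\begin{prop}\label{prop:interval}
Let $W$ be a finite, spanning and supercritical system of height $T$, and let $\delta>0$. There is an open interval $I\subset(T-\delta,T)$ such that $I\subset\cL(S)$ for almost every $S$.
\end{prop}

\begin{proof}
In this proof, words and lengths refer to the alphabet $W$.

\emph{Step 1: a supercritical system of smaller height.}
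Put $Z=\sum_w\|B_w\|^{2-h}>1$ and $p_w=\|B_w\|^{2-h}/Z$, and let $\Prob=p^\ZZ$. Call a word of length $2n+1$ \emph{high} if it is the central word of a sequence with $F=T$. We claim that a random word is high with probability $\lesssim e^{-cn}$, for some $c>0$.

If $F(\omega)=T$, then $Q(a(\omega),b(\omega))=0$ for one of finitely many bilinear forms $Q(a,b)=A(a,b)\pm T\xi(a)\xi(b)$. So if the central word of $\omega$ is high, then one of the numbers $|Q(a(\omega),b(\omega))|$ is exponentially small in $n$. For $b\in K^-(W)$ the linear form $Q(\cdot,b)$ is non-zero on $V$: either $\xi(b)\ne0$ and $Q(b,b)\ne0$, or $\xi(b)=0$ and $Q(\cdot,b)=A(\cdot,b)$. By compactness its norm is bounded below. Since $a$ and $b$ are independent, the claim follows from Lemma~\ref{lem:hyperplane}.

Take independent random words $z$ and $y$ of lengths $2n$ and $n^2$. No subword of $zyz$ of length $2n+1$ meets both copies of $z$. So $zyz$ contains a high word with probability $\lesssim n^2e^{-cn}$. We can therefore fix $z$ so that the set $Y$ of those $y$ for which $zyz$ contains no high word has probability $1-o(1)$ as $n\to\infty$. Call the words $zy$, $y\in Y$, \emph{low blocks}. No concatenation of low blocks contains a high word.

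Set aside one low block $e$, which will serve as a marker, and let $W_0$ consist of the others. Then
\[
\sum_{w\in W_0}\|B_w\|^{2-h}\ \ge\ \|B_z\|^{2-h}\,Z^{n^2}\,(1-o(1)),
\]
which exceeds $1$ for large $n$. Also, for large $n$, each word of a given length follows $z$ in some element of $W_0$. By stability $B_z^{-1}K^+(W_0)$ spans $V$. We fix $n$ so that $W_0$ is spanning and supercritical.

Let $T_0$ be the maximum of $F$ over the sequences whose central word is not high. By compactness $T_0<T$. We may assume that $T_0<T-\delta$.

\emph{Step 2: an interval of peak values.}
Choose a word $v$, whose length is a multiple of the block length $n^2+2n$, such that every sequence containing $v$ has $F>T-\delta$ at some position of $v$. For sequences $\omega$ in which $v$ starts at position $0$, put
\[
G(\omega):=\max_{-n\le j<|v|+n}F(\sigma^j\omega)\in(T-\delta,T].
\]
Consider the sequences $x^-v\,x^+$, where $x^-$ and $x^+$ are one-sided sequences of blocks from $W_0$. Once the two blocks next to $v$ are fixed, $G$ is the maximum of finitely many functions $A(a,b)/|\xi(a)\xi(b)|$ of $a=a(\omega)$ and $b=b(\omega)$. In a finite closed cover, some member has interior. So $G$ equals a single one of these functions on a smaller cylinder. On that cylinder $(a,b)$ ranges over the product of a projective image of $K^+(W_0)$ and one of $K^-(W_0)$. By Theorem~\ref{thm:lines}(2) and Proposition~\ref{prop:form}, the values $G(x^-v\,x^+)$ cover an open interval $J\subset(T-\delta,T)$.

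\emph{Step 3: a system for each value.}
A \emph{peak} is a word $e\,x\,v\,x'e$, where $x$ and $x'$ are finite concatenations of blocks from $W_0$. Its \emph{lower} and \emph{upper values} are the minimum and maximum of $G$ over all its extensions in $W^\ZZ$, with $v$ placed at position $0$. For $t\in J$ let $W_t$ consist of $W_0$ and of all peaks with upper value at most $t$. By Step~2 and the continuity of $G$, the set $W_t$ contains peaks with lower value arbitrarily close to $t$.

Cut the peaks into pieces of length $n^2+2n$. All of them start and end with $e$, and they have the same number of pieces equal to $e$. So no element of $W_t$ is a proper beginning or ending of another, and $W_t$ is a system. It contains $W_0$, so it is spanning and supercritical.

Choose a probability vector on $W_t$ as in Theorem~\ref{thm:lines}. Let $\cE_t$ be a Borel set of lines such that the law of $\ell(\omega)$ is equivalent to Lebesgue measure on $\cE_t$. We may assume that every line of $\cE_t$ meets the compact set $K^+(W)$.

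\emph{Step 4: passing from one system to another.}
Fix a countable basis of coordinate balls in the space of lines. By the Lebesgue density theorem, each $\cE_t$ fills more than half of one of these balls. By Baire's theorem, there is a single ball which works for a set of $t$ that is dense in some open interval $I\subset J$. Let $\cD$ be a countable dense subset of $I$ consisting of such $t$. Then
\[
\cE_t\cap\cE_{t'}\ \text{ has positive measure for all } t,t'\in\cD .
\]
The shift on $W_t^\ZZ$ is ergodic. So almost every sequence contains all letters of $W_t$ at positive times, and has $\ell(\sigma^m\omega)\in\cE_{t'}$ for infinitely many $m>0$. By~\eqref{eq:equivariance}, there is a null set $\cN$ of projective lines with the following property.
\begin{itemize}
\item[$(*)$] For all $t,t'\in\cD$, all $\ell\in\cE_t\setminus\cN$ and every peak in $W_t$, there is a word $w$ over $W_t$ which contains this peak and satisfies $B_w^{-1}\ell\in\cE_{t'}$.
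\end{itemize}
We enlarge $\cN$ so that it is invariant under the countable group generated by the matrices of $W$.

Fix $t_0\in\cD$ and a line $\ell\in\cE_{t_0}\setminus\cN$. Let $t$ be \emph{any} point of $I$, and choose $t_1,t_2,\ldots\in\cD$ tending to $t$. Applying $(*)$ repeatedly, we find words $w_k$ over $W_{t_k}$ such that $w_k$ contains a peak with lower value at least $t_k-2^{-k}$ and
\[
B_{w_0\cdots w_k}^{-1}\,\ell\in\cE_{t_{k+1}}\setminus\cN .
\]
Thus $\ell$ meets each of the nested compact sets $B_{w_0\cdots w_k}K^+(W)$. Hence it contains their common point $a$, whose future is $w_0w_1\cdots$.

Along this future, $F\le T_0$ at all late positions which are further than $n$ from the copies of $v$ at the centres of the peaks. Near the centre of a peak of $w_k$ we have $F\le t_k$, and for at least one of these peaks $F$ reaches $t_k-2^{-k}$. Therefore $L(a)=t$.

So every line of $\cE_{t_0}\setminus\cN$ carries all the values in $I$. This set has positive measure, and Lemma~\ref{lem:lines} finishes the proof.
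\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U$ be the union of the open intervals with rational endpoints which are contained in $\cL(S)$ for almost every $S$. Then $U\subset\cL(S)$ for almost every $S$. By Lemma~\ref{lem:system} with $u=h-2$, and Proposition~\ref{prop:interval},
\begin{equation}\label{eq:heightinU}
\Lambda\text{ spanning and }\eta(\Lambda)>h-2\quad\Longrightarrow\quad\hgt(\Lambda)\in\overline U .
\end{equation}
By Lemma~\ref{lem:glue}, every accumulation point of $\cT$ lies in $\overline U$. Put $E=\cT\setminus\overline U$. Then $\overline\cT\subset\overline U\cup E$, and~\eqref{eq:inT} gives the second inclusion. That $U$ is non-empty is shown in \S~\ref{sec:transition}.
\end{proof}

\section{Absolute continuity of the law of the line}\label{sec:lines}

We now prove Theorem~\ref{thm:lines}. Write $K^\pm=K^\pm(W)$ and $d=h-1$. The points $a$ and $b$ are independent, and we call their laws $\nu^+$ and $\nu^-$. Since $A>0$ on $C^+\times C^-$, the cone $C^+$ is disjoint from both $C^-$ and $-C^-$. Separating it from $-C^-$ gives a linear form which is positive on $C^+\cup C^-$. We work in the corresponding affine chart $\RR^d$. There $K^+$ and $K^-$ are bounded and at positive distance from each other.

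\subsection{The dimension of slices}
For fixed $b$, disintegrate $\nu^+$ over the lines through $b$:
\[
\nu^+=\int\nu_{b,\ell}\;d\bar\nu_b(\ell).
\]

\begin{lem}\label{lem:slices}
Almost surely, $\liminf_{r\to0}\log\nu_{b,\ell}(\BB(a,r))/\log r\ge\gamma$. The same holds with past and future exchanged.
\end{lem}

\begin{proof}
We do not use the spanning hypothesis here, so the two statements are symmetric. Let $\cP_n$ be the $\sigma$-algebra generated by the $\omega_i$ with $i<n$. For $n\ge0$ let $\cF_n$ be generated by $\cP_n$ and $\ell$. By~\eqref{eq:equivariance} we have $\cF_n=\sigma^{-n}\cF_0$. Write $w=\omega_0\cdots\omega_{n-1}$, and let $\kappa=\Ent(\omega_0\mid\cF_0)$ be the conditional entropy. The chain rule and the ergodic theorem give
\begin{equation}\label{eq:kappa}
\Ent(w\mid\cF_0)=n\kappa,\qquad -\frac1n\log\nu_{b,\ell}(B_wK^+)\to\kappa\quad\text{almost surely}.
\end{equation}

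To estimate $\kappa$, identify each $Y_b$ isometrically with $\RR^{h-2}$, measurably in $b$ and with the origin at its point of least norm. Let $y_j$ be the dyadic cube of side $2^{-j}$ which contains the coordinate of $\ell$. It takes finitely many values. Suppose that $\cP_n$ and $y_j$ are given. By Lemma~\ref{lem:estimates}(3), the coordinate of $\ell\circ\sigma^n$ is obtained from that of $\ell$ by a known affine map, with singular values $\gtrsim1$ and Jacobian $\asymp\|B_w\|^{h-2}$. So there are $\lesssim\|B_w\|^{h-2}$ possibilities for $y_j\circ\sigma^n$. The mean of $\log\|B_w\|$ is at most $n\chi(p)$. By stationarity,
\[
\Ent(y_j\mid\cP_0)=\Ent(y_j\circ\sigma^n\mid\cP_n)\le\Ent(y_j\mid\cP_n)+(h-2)n\chi(p)+O(1),
\]
uniformly in $j$ and $n$. By the symmetry of mutual information,
\[
n\Ent(p)-\Ent(w\mid\cP_0,y_j)=\Ent(y_j\mid\cP_0)-\Ent(y_j\mid\cP_n)\le(h-2)n\chi(p)+O(1).
\]
Letting $j\to\infty$ and then $n\to\infty$, we get $\kappa\ge\Ent(p)-(h-2)\chi(p)=2\gamma\chi(p)$.

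Fix $\epsilon>0$. Almost surely $\|B_w\|\le e^{n(\chi(p)+\epsilon/2)}$ for large $n$. No letter of $W$ begins another, so Lemma~\ref{lem:estimates}(2) gives
\[
K^+\cap\BB\bigl(a,e^{-2n(\chi(p)+\epsilon)}\bigr)\subset B_wK^+
\]
for large $n$. The lemma now follows from~\eqref{eq:kappa}.
\end{proof}

Part (1) of Theorem~\ref{thm:lines} follows by the mass distribution principle. By Lemma~\ref{lem:hyperplane}, the measure $\nu^+$ vanishes on hyperplanes. By the reversed form of Lemma~\ref{lem:slices}, the line $\ell$ almost surely contains two points of $K^-$, so $a$ almost surely lies in the span of $K^-$. Hence $K^-$ spans $V$, and Lemma~\ref{lem:hyperplane} shows that $\nu^-$ also vanishes on hyperplanes.

\subsection{Radial projections}
An \emph{$r$-tube} is the $r$-neighbourhood of a straight line in $\RR^d$.

\begin{thm}[Ren]\label{thm:Ren}
Let $\mu_-,\mu_+$ be $s$-Frostman probability measures on $\RR^d$ which have disjoint supports and vanish on hyperplanes. Let $0\le\alpha<\min\{s,d-1\}$. There is a Borel set $\Omega$ with $(\mu_-\times\mu_+)(\Omega)>0$ such that its sections $\Omega_b=\{a:(b,a)\in\Omega\}$ satisfy
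\[
\mu_+(\Omega_b\cap\TT)\lesssim r^\alpha
\]
for all $b$, all $r>0$ and all $r$-tubes $\TT$ through $b$.
\end{thm}

This is a special case of~\cite[Theorem~1.13]{Ren}. To apply that theorem, increase $\alpha$ slightly so that it is not an integer, put $k=\lceil\alpha\rceil$, and replace $s$ by $\min\{s,k\}$. For parameters $K$ and $r_0$, it gives the tube bound after two sets of pairs are removed. The first has measure at most a constant times a negative power of $K$. The second consists of the pairs lying in an $r_0$-neighbourhood of a $k$-plane which has mass at least $1/K$. We choose $K$ large, and then $r_0$ so small that the second set is empty. This is possible by compactness, because hyperplanes are null.

\begin{proof}[Proof of Theorem~\ref{thm:lines}(2)]
Let $s^\pm$ be the supremum of the $s\ge0$ for which the restriction of $\nu^\pm$ to some set of positive measure is $s$-Frostman. Put $m=\min\{s^+,s^-,d-1\}$. We claim that
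\begin{equation}\label{eq:bootstrap}
s^\pm\ge m+\gamma .
\end{equation}
This forces $m=d-1$, and hence $s^\pm>d-1=h-2$, as required.

By symmetry it is enough to treat $s^+$. Let $0<\gamma'<\gamma$. If $m>0$, take $0\leq\alpha<m$ and apply Theorem~\ref{thm:Ren} to normalized Frostman restrictions of $\nu^\pm$. We obtain a point $b$ and a set $P\subset K^+$ with $\nu^+(P)>0$ such that
\[
\nu^+(P\cap\TT)\lesssim r^\alpha\quad\text{for all $r$-tubes $\TT$ through }b,
\]
and such that Lemma~\ref{lem:slices} holds for this $b$ and $\nu^+$-almost every $a$. If $m=0$, the same is trivially true with $\alpha=0$.

Write $\ell_a$ for the line through $a$ and $b$. For almost every $a\in P$ we have $\nu_{b,\ell_a}(P)>0$. So there are $M$ and a subset $P'\subset P$ of positive measure such that
\[
\nu_{b,\ell_a}(P)\ge1/M,\qquad\nu_{b,\ell_a}(\BB(a,r))\le Mr^{\gamma'}\qquad\text{for all }a\in P',\ r>0 .
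\]
Let $\BB$ be a ball of radius $r$ centred in $P'$. The lines $\ell_a$ with $a\in P'\cap\BB$ meet $K^+$ inside one $O(r)$-tube $\TT$ through $b$. Hence they have $\bar\nu_b$-measure at most $M\nu^+(P\cap\TT)\lesssim r^\alpha$. On each of them, $\BB$ has conditional measure at most $M(2r)^{\gamma'}$. Therefore $\nu^+(P'\cap\BB)\lesssim r^{\alpha+\gamma'}$, which proves~\eqref{eq:bootstrap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}(3)]
Let $\mu_\pm$ be $s$-Frostman restrictions of $\nu^\pm$, with $s>d-1$. We use the $L^2$ argument of Marstrand, Kaufman and Mattila, see~\cite{Mattila}. For a smooth density $\mu$, let $R\mu(\ell)$ be its integral along the straight line $\ell$. Plancherel's theorem in each direction gives
\[
\int|R\mu(\ell)|^2\,d\ell=c_d\int_{\RR^d}|\widehat\mu(z)|^2\,|z|^{-1}\,dz .
\]
By~\eqref{eq:Frostman} the right-hand side is finite for $\mu_\pm$. So if $\mu_\pm^\epsilon$ are mollifications, the functions $R\mu^\epsilon_\pm$ converge in $L^2$ as $\epsilon\to0$.

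Lebesgue measure on pairs of points is a constant times $|a-b|^{d-1}\,da\,db\,d\ell$, where $da$ and $db$ denote length along $\ell$. Hence the image of $\mu_+^\epsilon\times\mu_-^\epsilon$ in the space of lines has density $\lesssim R\mu^\epsilon_+\cdot R\mu^\epsilon_-$. This bound converges in $L^1$, so the image of $\mu_+\times\mu_-$ is absolutely continuous.

Now let $\cN$ be a null set of projective lines. Enlarge it so that it is invariant under the group generated by the matrices of $W$. The event $\{\ell(\omega)\in\cN\}$ is shift invariant, and we have just seen that its probability is less than one. By ergodicity its probability is zero.
\end{proof}

\section{The area form on Cantor sets}\label{sec:form}

\begin{proof}[Proof of Proposition~\ref{prop:form}]
Fix $v_0$ with $\xi(v_0)=1$ and let $H=\ker\xi$, a space of dimension $h-1$. Write $a=v_0+x$ and $b=v_0+y$ with $x,y\in H$. Our function becomes
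\[
\Phi(x,y)=A(x,y)+\phi(x)-\phi(y),\qquad\text{where }\phi:=A(\cdot,v_0).
\]
The given measures $\mu_1,\mu_2$ on $H$ are $(h-1-c)$-Frostman for some $0<c<1$. By covering fibres with balls, one sees that their images under a linear surjection $H\to\RR^q$ are $(q-c)$-Frostman.

Let $k$ be the rank of $A|_H$. It is even and at least $2$. There are linear surjections $P_1,P_2\colon H\to\RR^k$, whose kernel is the radical of $A|_H$, such that $A(x,y)=P_1x\cdot P_2y$. Choose a Schwartz function $\psi\ge0$ on $\RR^k$ which is positive on $P_2K_2$ and has compactly supported Fourier transform. Let $m$ be the image of $\mu_1\times(\psi\circ P_2)\mu_2$ under $\Phi$. It is a non-zero measure supported on $\Phi(K_1\times K_2)$. We show that $\widehat m$ is integrable. Then $m$ has a continuous density, and the proposition follows.

For $\zeta\in\RR$ define complex measures on $\RR^k$ by
\[
\alpha_\zeta:=(P_1)_*(e^{-i\zeta\phi}\mu_1),\qquad\beta_\zeta:=(P_2)_*(e^{i\zeta\phi}\mu_2).
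\]
Then $\widehat m(\zeta)=\int\psi(z)\,\widehat{\alpha_\zeta}(\zeta z)\,d\beta_\zeta(z)$. Let $R\geq 1$ and $R\le|\zeta|\le2R$. The integrand is a Schwartz function whose Fourier transform is supported in a ball of radius $CR$. Parseval's identity and Cauchy--Schwarz give
\begin{equation}\label{eq:CS}
|\widehat m(\zeta)|\lesssim R^{-k/2}\Bigl(\int\frac{|\widehat{\alpha_\zeta}(z)|^2}{(1+|z|/R)^{2}}\,dz\Bigr)^{1/2}\Bigl(\int_{|z|\le CR}|\widehat{\beta_\zeta}(z)|^2\,dz\Bigr)^{1/2}.
\end{equation}

\emph{Case $k\ge4$.} By~\eqref{eq:Frostman}, summed over dyadic shells, both integrals in~\eqref{eq:CS} are $\lesssim R^c$. So $|\widehat m(\zeta)|\lesssim|\zeta|^{c-2}$, which is integrable at infinity.

\emph{Case $k=2$.} The radical of $A|_H$ has codimension $3$ in $V$. If $\phi$ vanished on it, it would lie in the radical of $A$, which has codimension at least $4$. So the maps $(P_1,\phi)$ and $(P_2,-\phi)$ from $H$ to $\RR^3$ are onto. Hence $\widehat{\alpha_\zeta}(z)$ and $\widehat{\beta_\zeta}(z)$ are the Fourier transforms, at the point $(z,\zeta)$, of two $(3-c)$-Frostman measures on $\RR^3$. Integrate~\eqref{eq:CS} in $\zeta$, and apply Cauchy--Schwarz and~\eqref{eq:Frostman} in $\RR^3$. This gives
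\[
\int_{R\le|\zeta|\le2R}|\widehat m(\zeta)|\,d\zeta\lesssim R^{c-1},
\]
which is summable over $R=1,2,4,\dots$
\end{proof}

\section{The transition point}\label{sec:transition}

\subsection{The dimension of the sets of directions}
Let $\eta(t)$ be the supremum of the entropies of the spanning horseshoes of height less than $t$, or $0$ if there are none.

\begin{prop}\label{prop:dimension}
For almost every $S$ and all $t$,
\[
\dim\{\theta:L_S(\theta)<t\}=\max\Bigl\{0,\ \frac{\eta(t)-h+2}{2}\Bigr\}.
\]
\end{prop}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:approx} and Proposition~\ref{prop:upper}. For the lower bound, let $\Lambda$ be spanning and let $u$ be rational with $h-2<u<\eta(\Lambda)$. Take a system as in Lemma~\ref{lem:system}, and $p$ with $\Ent(p)>u\chi(p)$. By parts (1) and (3) of Theorem~\ref{thm:lines}, a set of lines of positive measure meets $K^+(W)$ in dimension at least $(u-h+2)/2$. By Lemma~\ref{lem:lines}, for almost every $S$ the set $\{\theta:L_S(\theta)\le\hgt(\Lambda)\}$ has at least this dimension. There are only countably many pairs $(\Lambda,u)$.
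\end{proof}

\subsection{A bound by the Siegel--Veech constant}
Recall that the mean number of oriented saddle connections of length at most $r$, over the surfaces of area one in $\cM$, equals $\pi c(\cM)r^2$, see~\cite{Veech}. The next argument uses H\"aggstr\"om's mass transport method~\cite{Hag}. For geodesics in invariant random subsets of the hyperbolic plane, see also~\cite{BJST}.

\begin{lem}\label{lem:percolation}
There is an absolute constant $C$ such that $\dim\{\theta:L_S(\theta)<C\,c(\cM)\}>0$ for a set of $S$ of positive measure.
\end{lem}

\begin{proof}
Fix a Schottky group $\Gamma\subset\SL(2,\RR)$ on two generators. Its Cayley graph, with edges given by left multiplication, is a tree of degree $4$. Define $\epsilon$ by $\pi c(\cM)\epsilon^2=1/5$. For a random surface $S$ of area one, keep an edge if $\sys(gS)\ge\epsilon$ at both of its endpoints $g$. The law of this random forest is invariant under right translations. Each edge is kept with probability at least $3/5$, so the expected degree exceeds $2$.

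By mass transport, vertices in finite components have mean degree less than $2$. So infinite components occur, and their vertices have mean degree greater than $2$. By~\cite[Theorem~7.2]{BLPS}, such a forest has, with positive probability, a component whose critical percolation probability is less than one. The boundary of such a tree has positive Hausdorff dimension~\cite{Lyons}.

The Cayley graph is quasi-isometrically embedded in the hyperbolic plane, and its boundary map is bi-H\"older. So the ends of the component give a set of directions $\theta$ of positive dimension. Each of the rays $g_tr_\theta$ eventually stays within an absolute distance of the component. Hence $\liminf_t\sys(g_tr_\theta S)\gtrsim\epsilon$, and (R1) gives $L_S(\theta)\lesssim\epsilon^{-2}$, with absolute constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transition}]
We claim that $\eta(t)>h-2$ if and only if $U$ meets $(0,t)$. One implication is~\eqref{eq:heightinU}. Conversely, by~\eqref{eq:inT} every point of $U$ is an accumulation point of $\cT$, so Lemma~\ref{lem:glue} applies to it.

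With Proposition~\ref{prop:dimension}, the claim gives the assertions on dimension. With Lemma~\ref{lem:percolation}, it then shows that $U\ne\varnothing$ and $t_*\le C\,c(\cM)$. If $t>t_*$, then $U\cap(0,t)$ contains an interval. If $t<t_*$, then $\cL(S)\cap(0,t)$ lies in $E\cap[0,t]$, which has no accumulation point and so is finite.
\end{proof}

\appendix

\section{Limit sets and hyperplanes}\label{sec:appendix}

\begin{lem}\label{lem:null}
Let $H\subset\RR^D$ be a subspace of dimension $k\ge2$, and fix $\pi$ and $N$. Let $K\subset\PP H$ be the set of $\lambda$ with an infinite Rauzy path from $\pi$ all of whose subpaths of length $N$ have positive matrices. Then $K$ has measure zero in $\PP H$.
\end{lem}

\begin{proof}
Identify $\PP\Delta$ with the open unit simplex $\Delta_1$. There is $\epsilon>0$ such that all normalized iterates of points of $K$ lie in $Q=\{\lambda\in\Delta_1:\min_i\lambda_i\ge\epsilon\}$. Suppose that the cell $\PP(H\cap B_w\Delta)$ meets $K$, and put $H'=B_w^{-1}H$.

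A homothety of ratio $1+\epsilon$ centred in $H'\cap Q$ maps this set into $H'\cap\Delta_1$. So $Q$ occupies a fraction at most $(1+\epsilon)^{-1}$ of $H'\cap\Delta_1$. The projective map from $H'\cap\Delta_1$ onto the cell has Jacobian proportional to $\|B_w\lambda\|_1^{-k}$. On $Q$ this is at most $\epsilon^{-k}$ times its infimum over $\Delta_1$. Hence $K$ occupies a fraction at most $1-c$ of the cell, where $c>0$ does not depend on $w$.

As $n\to\infty$, the union of the cells with $|w|=n$ which meet $K$ decreases to $K$. So the measure of $K$ is at most $1-c$ times itself.
\end{proof}

The next lemma is a simple case of Guivarc'h's regularity of stationary measures.

\begin{lem}\label{lem:hyperplane}
Let $W$ be a system such that $K^+(W)$ spans $V$, and let $\nu^+$ be the law of $a$ under $p^\ZZ$. Then $\nu^+$ vanishes on hyperplanes. If $W$ is finite, there is $\beta>0$ such that
\[
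\nu^+\{a:|\psi(a)|\le r\|\psi\|\}\lesssim r^\beta
\]
for all non-zero linear forms $\psi$ on $V$. The same holds for the past.
\end{lem}

\begin{proof}
Choose words $q_1,\dots,q_h$ of a common length $j$ such that any choice of one point from the closure of each $B_{q_i}K^+(W)$ is a basis. By compactness there is $c>0$ such that every linear form $\psi$ satisfies $|\psi|\ge c\|\psi\|$ on all of one of these $h$ sets.

Cut the future into consecutive words of length $j$, and let $w$ be the concatenation of the first $i$ of them. Given $w$, the next word is one suited to the form $\psi\circ B_w$ with probability at least some $c'>0$. In that case
\[
|\psi(a)|\ge\frac{c\,\|\psi\|}{\|B_w\|\,\|B_w^{-1}\|}>0 .
\]
The probability that this happens for no $i<n$ is at most $(1-c')^n$. This proves the first claim. If $W$ is finite, the denominator is at most $e^{Cn}$ for $i<n$, which proves the second.
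\end{proof}

\end{document}
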